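\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\fp}{\mathfrak{p}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{conj}{Conjecture}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Van der Corput constants of $k$-th powers]{Sharp bounds for the van der Corput constants of $k$-th powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ruzsa and Montgomery asked how small the constant term of a normalized nonnegative cosine polynomial can be if its frequencies are squares not exceeding $N$. We show that the answer is
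\[
\exp\big(-(\tfrac{\pi}{2}+o(1))\sqrt{\log N\log\log N}\big),
\]
and we prove the corresponding formula for $k$-th powers for every even $k$. If the coefficients must be nonnegative, we show that the answer has order $1/\log N$ for every $k\geq2$.

For the upper bounds we dilate the $k$-th powers at random. The resulting main term is truncated and then turned back into a combination of positive kernels by the M\"obius inversion argument of Cook and Hughes. The matching lower bound for even $k$ comes from Harnack's inequality in a strip.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Fix an integer $k\geq2$ and consider cosine polynomials with real coefficients
\begin{equation}\label{T}
T(\xi)=a_0+\sum_{1\leq n\leq N^{1/k}}a_n\cos(2\pi n^k\xi),\qquad T\geq0,\quad T(0)=1.
\end{equation}
The \emph{van der Corput constant} $\gamma_k(N)$ is the infimum of $a_0$ over all such $T$. We write $\gamma_k^+(N)$ for the infimum over those $T$ in which every $a_n$ is nonnegative.

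Kamae and Mend\`es France \cite{KM} proved that $\gamma_k(N)\to0$ in their study of van der Corput's difference theorem, and Ruzsa \cite{Ru} began the quantitative theory. The constant has several meanings; see \cite[Chapter 2]{Mo}. It is the largest mass at $0$ of a probability measure on $\R/\Z$ whose Fourier coefficients vanish at the positive $k$-th powers up to $N$. It is also the linear programming bound in the Furstenberg--S\'ark\"ozy problem: a subset of $\{1,\dots,N\}$ with no nonzero $k$-th power difference has density at most $2\gamma_k(N)$.

The problem of estimating these constants, above all for the squares, was posed by Ruzsa \cite{Ru} and Montgomery \cite[Problem 3]{Mo}. The first published upper bound is due to Slijep\v{c}evi\'c \cite{Sl}, who also records a lower bound of Ruzsa.

\begin{thma}
We have $(\log N)^{-1}\lesssim\gamma_2^+(N)\lesssim(\log N)^{-1/3}$.
\end{thma}

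According to \cite{Sl}, Ruzsa had announced $\gamma_2(N)\lesssim(\log N)^{-1/2}$ without publishing a proof. For odd $k$, Nin\v{c}evi\'c and Slijep\v{c}evi\'c \cite{NS} obtained the upper bound $(\log N)^{-1/k}$. Green \cite{Gr} showed that coefficients of both signs can do far better, by proving a power saving for the analogous constant of the shifted primes. Fan and Lott \cite{FL} used the van der Corput property of the squares to improve the density bounds then known for sets without square differences (compare \cite{GS}), and they also proved a lower bound. Their work and that of Fan, Lott, Magyar, Matolcsi and Ruzsa \cite{FLMMR} show that squares and cubes behave differently.

\begin{thmb}
There is $c>0$ with $\gamma_3(N)\lesssim N^{-c}$. There is no $c>0$ with $\gamma_2(N)\lesssim N^{-c}$.
\end{thmb}

Even powers are squares, so no even $k$ admits a power saving. The purpose of this paper is to determine the true decay for all even $k$, including the constant in the exponent, and to close the gap in Theorem~A.

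\begin{rem}
A power saving for the density problem itself has recently been announced in \cite{OA}. Our results do not improve on that bound. They determine how far the linear programming bound falls short of it.
\end{rem}

\subsection{The main results}

The answer depends on how far the Gauss sums of degree $k$ are from being real. For a prime $p$ put
\[
b_p:=\frac1{\sqrt p}\max_{a}\Big|\sum_{n=1}^p\sin\frac{2\pi an^k}{p}\Big|\in[0,k-1],
\qquad
\sigma_k:=\lim_{y\to\infty}\frac{1}{\#\{p\leq y\}}\sum_{p\leq y}b_p^2.
\]
Lemma~\ref{hecke} shows that the limit exists and that it is positive for even $k$.

\begin{thm}\label{main}
Let $k\geq2$ be even. As $N\to\infty$,
\[
\gamma_k(N)=\exp\Big(-\Big(\frac{\pi}{2\sqrt{k\sigma_k}}+o(1)\Big)\sqrt{\log N\log\log N}\Big).
\]
\end{thm}

The same construction shows that Ruzsa's lower bound in Theorem~A is sharp.

\begin{thm}\label{plus}
For every $k\geq2$ we have $\gamma_k^+(N)\eqsim1/\log N$.
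\end{thm}

Here are the theorems in some particular cases.
\begin{itemize}
\item {\bf Squares}: We have $\sigma_2=1/2$, so
\[
\log\frac1{\gamma_2(N)}\sim\frac\pi2\sqrt{\log N\log\log N}.
\]
Only the primes $p\equiv3\pmod4$ contribute to $\sigma_2$.
\item {\bf Fourth powers}: We have $\sigma_4=1+1/\pi$, so the constant in Theorem~\ref{main} is $\pi/(4\sqrt{1+1/\pi})$.
\item {\bf Odd powers}: All $b_p$ vanish, so the obstruction behind Theorem~\ref{main} is absent, as Theorem~B suggests. Theorem~\ref{plus} replaces the exponent $1/k$ of \cite{NS} by $1$.
\end{itemize}

\begin{rem}
Our description of \cite{FL} follows the account in \cite{FLMMR}, and we have not seen its precise estimates. We therefore claim no priority for the order of magnitude of $\log\gamma_2(N)$, and our constructions for squares may overlap with theirs. To our knowledge the asymptotic formula of Theorem~\ref{main} and the upper bound of Theorem~\ref{plus} are new. No result of \cite{FL} or \cite{FLMMR} is used below.
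\end{rem}

Our argument does not identify the constant in Theorem~\ref{plus}.

\begin{conj}
For every $k\geq2$ the quantity $\gamma_k^+(N)\log N$ converges as $N\to\infty$.
\end{conj}

\subsection{Notation}

\begin{itemize}
\item Throughout, $N$ is large, $M=N^{1/k}$, $0<\eps<1/(10k)$ and $\alpha=\pi/2-4\eps$.
\item $f\lesssim g$ and $f=O(g)$ mean $|f|\leq Cg$, and $f\eqsim g$ means $f\lesssim g\lesssim f$. Constants may depend on $k$ and $\eps$. In $O_k$ they depend on $k$ only.
\item $e(t)=e^{2\pi it}$, $\mu$ is the M\"obius function, and $v_p$ is the valuation at the prime $p$.
\item For $x\in\Q$ with denominator $q$ we put $S(x)=q^{-1}\sum_{n=1}^qe(n^kx)$.
\item We write $x\equiv\sum_px_p\pmod1$, where the denominator of $x_p$ is a power of $p$. The \emph{level} $j_p(x)$ is the least $j\geq0$ with $p^{kj}x_p\in\Z$.
\item $P_j(z)=e^{-z}z^j/j!$ and $F_j(z)=\sum_{l\geq j}P_l(z)$, with $F_j=1$ for $j\leq0$. These functions are entire, and $F_j'=P_{j-1}$ for $j\geq1$.
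\end{itemize}

\section{Reduction to the arithmetic main term}

The upper bound in Theorem~\ref{main} has three steps.
\begin{enumerate}
\item Use the circle method to reduce the problem to finding a combination of the complete sums $S(m^kx)$ whose real part is almost nonnegative at every rational $x$.
\item Find an average of Euler products with this property, ignoring the size of $m$.
\item Truncate the Euler products so that only $m\leq M$ occur.
\end{enumerate}
The third step follows Cook and Hughes \cite{CH}. In their study of lacunary maximal functions they use M\"obius inversion to write a truncated sum of primitive major arc terms as a combination of complete ones, whose kernels are nonnegative and given by congruences. The use of complete sums in that setting goes back to Bourgain \cite{Bo}. Truncated expansions and an archimedean weight of Gamma type also appear in \cite{Gr}, and geometric weights on $p$-adic valuations appear in \cite{Sl}; see also \cite{MR}.

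We recall the standard facts about $S$ from \cite[Chapter 4]{Va}. If $x$ has denominator $q$, then $|S(x)|\lesssim q^{-1/k}$. For every $m\geq1$,
\[
S(m^kx)=\prod_pS(p^{kv_p(m)}x_p).
\]
If $p\nmid k$ and $0\leq v<j=j_p(x)$, then
\begin{equation}\label{S2}
S(p^{kv}x_p)=p^{-(j-1-v)}s_p,\qquad |s_p|\leq kp^{-1/2},\quad|\Im s_p|\leq b_pp^{-1/2}.
\end{equation}
Here $s_p=S(p^{k(j-1)}x_p)$, which equals either $1/p$ or $S(a/p)$ with $p\nmid a$. Consequently, for all primes $p$,
\begin{equation}\label{S3}
|S(p^{kv}x_p)|\lesssim p^{-1/2-(j-1-v)}\qquad(0\leq v<j=j_p(x)).
\end{equation}

\begin{lemma}\label{transfer}
There is $\kappa=\kappa(k,\eps)>0$ with the following property. Let $D\leq M^{1-\eps}$ be a positive integer, let $R=M^\kappa$ and let $\eta\geq0$. Let $C(m)$ be real numbers which vanish unless $m\mid Dr$ for some $r\leq R$, and suppose that $\sum_m|C(m)|\leq R^2$. Put $A(x)=\sum_mC(m)S(m^kx)$. Assume that $A(0)\geq1/2$ and that
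\[
|A(x)|\leq2,\qquad\Re\big(e^{i\theta}A(x)\big)\geq-\eta\qquad(x\in\Q,\ |\theta|\leq\eps).
\]
Then $\gamma_k(N)\lesssim\eta+\exp(-(\log N)^{2/3})$. If every $C(m)$ is nonnegative, the same bound holds for $\gamma_k^+(N)$.
\end{lemma}

\begin{proof}
Put $a=\eps/2$, $\eta_0=\exp(-(\log N)^{2/3})$ and $t_0=\exp(-(\log N)^{3/4})$. The function
\[
\omega(t)=k\,\Gamma(a)^{-1}(\log N)^at^{ka-1}N^{-t^k}
\]
is a decreasing probability density on $(0,\infty)$, under which $t^k\log N$ has the Gamma distribution of shape $a$. Its mass outside $(t_0,1]$ is $O(\eta_0)$, and $\omega(t_0)=N^{o(1)}$. Hence
\begin{equation}\label{I}
I(y):=\int_{t_0}^1\omega(t)e(yt^k)\,dt=\Big(1-\frac{2\pi iy}{\log N}\Big)^{-a}+O(\eta_0).
\end{equation}
The main term has modulus at most $1$ and argument in $[-\eps,\eps]$. Define
\[
K_m(\xi)=\frac mM\sum_{t_0M<mn\leq M}\omega\Big(\frac{mn}M\Big)e\big((mn)^k\xi\big),\qquad K=\sum_mC(m)K_m.
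\]

Let $Q=M^{\eps/10}$, $c=2^{-k}$ and $\kappa=c\eps/30$. If $C(m)\neq0$, then $X:=M/m\geq Q^9$. Fix $\xi\in\R$. Call $x\in\Q$ \emph{major for $m$} if $|\xi-x|\leq Q/N$ and $m^kx$ has denominator at most $Q$.

Suppose that no rational is major for $m$. Dirichlet's theorem with parameter $X^k/Q$ then approximates $m^k\xi$ by a fraction with denominator in $(Q,X^k/Q]$. Weyl's inequality \cite[Lemma 2.4]{Va} and partial summation give $|K_m(\xi)|\leq N^{o(1)}Q^{-2c}\leq Q^{-c}$. Suppose instead that $x$ is major for $m$. Splitting $n$ into residue classes and comparing sums with integrals, at a cost of $N^{o(1)}Q^2/X$, gives
\begin{equation}\label{major}
K_m(\xi)=S(m^kx)\,I(N(\xi-x))+O(Q^{-c}).
\end{equation}

Let $x$ be major for $m\mid Dr$ and let $x'$ be major for $m'\mid Dr'$. They have a common denominator of size at most $Q^2(Drr')^k<N/(2Q)$, so $x=x'$. Thus at most one rational $x$ occurs. If one does, then \eqref{major} holds for every $m$ in the support of $C$, because when $x$ is not major for $m$ both $K_m(\xi)$ and $S(m^kx)$ are $O(Q^{-c})$.

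Since $R^2Q^{-c}=Q^{-c/3}$, we conclude that $K(\xi)$ equals either $O(\eta_0)$ or $A(x)I(N(\xi-x))+O(\eta_0)$. By \eqref{I}, $\Re K\geq-B$ for some $0<B\lesssim\eta+\eta_0$. At $\xi=0$ we have $x=0$, so $K(0)\geq1/3$. The polynomial $T=(B+\Re K)/(B+K(0))$ is of the form \eqref{T} with $a_0\leq3B$. Its coefficients are nonnegative if the $C(m)$ are.
\end{proof}

We now describe the main term. Given random variables $V_p$ with values in $\{0,1,2,\dots\}$, set
\[
\varphi_p(x)=\E\,S(p^{kV_p}x_p).
\]
Then $|\varphi_p(x)|\leq1$, and $\varphi_p(x)=1$ if $j_p(x)=0$. By \eqref{S2}, for $p\nmid k$ and $j=j_p(x)\geq1$,
\begin{equation}\label{local}
\varphi_p(x)=\Prob(V_p\geq j)+s_p\sum_{l=0}^{j-1}p^{-l}\,\Prob(V_p=j-1-l).
\end{equation}
Let $p_0\geq k$ and $\rho\in[3/4,1)$ be constants, and let $u>0$. For $p\leq p_0$ take $V_p$ geometric, with $\Prob(V_p\geq j)=\rho^j$. For $p>p_0$ take $V_p$ Poisson with mean $u\la_p$, where
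\[
\la_p=(b_p+\eps)p^{-1/2}.
\]
Put $\Phi_u(x)=\prod_p\varphi_p(x)$. Roughly speaking, the imaginary parts in \eqref{local} move $u$ by at most one unit in the imaginary direction. Against the weight $e^{-\alpha u}$ such a move is a rotation by at most $\alpha<\pi/2$. The next statement makes this precise.

\begin{prop}\label{positive}
One can choose $p_0$ and $\rho$, depending only on $k$ and $\eps$, so that for all large $U$, all $x\in\Q$ and all $|\theta|\leq\eps$,
\[
\Re\Big(e^{i\theta}\int_{\eps U}^U\alpha e^{-\alpha(u-\eps U)}\Phi_u(x)\,du\Big)\geq-e^{-\alpha(1-\eps)U}.
\]
\end{prop}

The truncation is made relative to a modulus which records the lower tails of the $V_p$. Let $\ell=(1+o(1))\log U$. For $0\leq z\leq kU$ define
\[
J(z)=\min\{j\geq0:P_j(z)\geq e^{-\ell}\}.
\]
Since $P_{\lfloor z\rfloor}(z)\gtrsim(1+z)^{-1/2}$, this is well defined and $J(z)\leq z$. Also $J(z)=0$ exactly when $z\leq\ell$.

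\begin{prop}\label{truncate}
Suppose that $\log R\eqsim U^2/\log U$ and that $U$ is large. Take $e^{-\ell}=(\log U)^3/U$ and $D=\prod_{p>p_0}p^{J(U\la_p)}$. For $0<u\leq U$ there are real numbers $C_u(m)$, continuous in $u$ and vanishing unless $m\mid Dr$ for some $r\leq R$, such that
\[
\sum_m|C_u(m)|\leq R^2,\qquad\sup_{x\in\Q}\Big|\Phi_u(x)-\sum_mC_u(m)S(m^kx)\Big|\leq e^{-2U}.
\]
\end{prop}

The size of the modulus is given by the following lemma, which also serves for the lower bound. For $|t|<1$ let $\sigma(t)$ be the mean value of $(b_p+t)_+^2$ over the primes. It exists by Lemma~\ref{hecke}, and $\sigma(t)=\sigma_k+O_k(|t|)$.

\begin{lemma}\label{count}
Fix $|t|<1$ and put $z_p=U(b_p+t)_+p^{-1/2}$. As $U\to\infty$,
\[
\sum_pJ(z_p)\log p=(\sigma(t)+o(1))\frac{U^2}{2\ell}.
\]
For $B\geq1$, the primes with $z_p>B\ell$ contribute $O_k(U^2/(B\ell))$ to this sum.
\end{lemma}

These three statements are proved in the next three sections.

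\begin{proof}[Proof of the upper bound in Theorem~\ref{main}]
Take $R=M^\kappa$ and
\[
U=\big((1-2\eps)\,\sigma(\eps)^{-1}\log M\log\log M\big)^{1/2}.
\]
Then $2\log U\sim\log\log M$. Proposition~\ref{truncate} applies, and Lemma~\ref{count} gives $D\leq M^{1-\eps}$. Put
\[
C(m)=\int_{\eps U}^U\alpha e^{-\alpha(u-\eps U)}C_u(m)\,du.
\]
Recall that $|\Phi_u|\leq1$ and $\Phi_u(0)=1$. By Propositions~\ref{positive} and \ref{truncate}, the hypotheses of Lemma~\ref{transfer} hold with $\eta=2e^{-\alpha(1-\eps)U}$. Hence $\gamma_k(N)\lesssim e^{-\alpha(1-\eps)U}$. Since $\log M=k^{-1}\log N$ and $\eps$ is arbitrary, the bound follows.
\end{proof}

\section{Truncating the main term by M\"obius inversion}

In this section we prove Proposition~\ref{truncate}. The primitive parts of the complete sums are
\[
\Delta_d(x):=\sum_{m\mid d}\mu(d/m)S(m^kx)=\prod_p\delta_{p,v_p(d)},
\]
where $\delta_{p,0}=S(x_p)$ and $\delta_{p,l}=S(p^{kl}x_p)-S(p^{k(l-1)}x_p)$ for $l\geq1$. Note that $\delta_{p,l}=0$ for $l>j_p(x)$. Summation by parts gives
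\begin{equation}\label{complete}
\sum_{l=0}^J\Prob(V_p\geq l)\,\delta_{p,l}=\E\,S(p^{k\min(V_p,J)}x_p).
\end{equation}
So with $c_u(d)=\prod_p\Prob(V_p\geq v_p(d))$ we have, for each $x$, the finite expansion
\[
\Phi_u(x)=\sum_dc_u(d)\Delta_d(x).
\]

\begin{proof}[Proof of Proposition~\ref{truncate}]
Write $J_p=v_p(D)$, and group the terms of the expansion according to $r=d/\gcd(d,D)$. For given $r$ we have $v_p(d)=J_p+v_p(r)$ when $p\mid r$, while $v_p(d)$ runs over $0,\dots,J_p$ when $p\nmid r$. By \eqref{complete} the group equals
\begin{equation}\label{group}
\Omega_r(x)=\prod_{p\mid r}\Prob\big(V_p\geq J_p+v_p(r)\big)\,\delta_{p,J_p+v_p(r)}\ \prod_{p\nmid r}\E\,S(p^{k\min(V_p,J_p)}x_p).
\end{equation}
Each factor with $p\nmid r$ is a convex combination of complete sums. Multiplying out, $\Omega_r$ is a combination of the $S(m^kx)$ with $m\mid Dr$, and the absolute values of its coefficients add up to at most $\prod_{p\mid r}2\leq r$. Let $C_u(m)$ be the resulting coefficients of $\sum_{r\leq R}\Omega_r$. It remains to show that $\sum_{r>R}|\Omega_r(x)|\leq e^{-2U}$.

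Put $\tau=3U/\log R\eqsim(\log U)/U$ and $Y=(10kU)^2$. We claim that for all $l\geq1$,
\begin{equation}\label{tail}
p^{l\tau}\,\Prob(V_p\geq J_p+l)\leq
\begin{cases}1,&p\leq Y,\\ 1/2,&p>Y.\end{cases}
\end{equation}
The probabilities are nondecreasing in $u$, so we may take $u=U$. For $p\leq p_0$ the claim holds because $\rho p^\tau\leq1$ for large $U$. For $p>Y$ the left side is at most $(p^\tau U\la_p)^l\leq(Y^\tau/10)^l$, and $Y^\tau\to1$.

Now let $p_0<p\leq Y$ and $z=U\la_p$. The ratio $F_j(z)/P_j(z)=\sum_{n\geq0}z^nj!/(j+n)!$ decreases in $j$. So for $j\geq J_p$,
\[
\frac{F_{j+1}(z)}{F_j(z)}=1-\frac{P_j(z)}{F_j(z)}\leq1-P_{J_p}(z)\leq1-e^{-\ell}\leq p^{-\tau},
\]
where the last step uses $\tau\log Y\lesssim(\log U)^2/U$. This proves \eqref{tail}.

By \eqref{group} and Rankin's trick, $\sum_{r>R}|\Omega_r(x)|\leq R^{-\tau}\prod_pE_p$, where
\[
E_p=\big|\E\,S(p^{k\min(V_p,J_p)}x_p)\big|+\sum_{l\geq1}p^{l\tau}\,\Prob(V_p\geq J_p+l)\,|\delta_{p,J_p+l}|.
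\]
If $j_p(x)\leq J_p$, the sum vanishes and $E_p\leq1$. Otherwise \eqref{S3} shows that the first term is $O(p^{-1/2})$ and that $\sum_{l\geq1}|\delta_{p,l}|\leq1+O(p^{-1/2})$. By \eqref{tail} we then have $E_p\leq1+O(p^{-1/2})$ for $p\leq Y$ and $E_p\leq1$ for $p>Y$. Therefore $\prod_pE_p\leq\exp(O(U/\log U))$. Since $R^{-\tau}=e^{-3U}$, the proposition follows.
\end{proof}

\section{The positivity estimate}

We first isolate the real variable argument, which is used for both theorems.

\begin{lemma}\label{rotate}
For each $C_0\geq1$ there is $\delta=\delta(\eps,C_0)\in(0,1)$ with the following property. Let $G:[u_0,\infty)\to(0,1]$ be smooth, and suppose that $g=G'/G$ satisfies $g\geq0$ and $-\delta g\leq g'\leq0$. Let $Z$ be a continuous complex function with $|Z|\leq C_0g$ and $|\Im Z|\leq g$. Then
\[
\Re\Big(e^{i\theta}\int_{u_0}^\infty e^{-\alpha u}G(u)e^{Z(u)}\,du\Big)\geq0\qquad(|\theta|\leq2\eps).
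\]
\end{lemma}

\begin{proof}
Since $G$ is bounded, $g$ decreases to $0$. Let $u_1$ be the least $u\geq u_0$ with $g(u)\leq\alpha+\eps$. For $u\geq u_1$ we have $|\theta+\Im Z|\leq\pi/2-\eps$, so
\[
\Re(e^{i\theta+Z})\geq c:=e^{-2C_0}\sin\eps.
\]
If $u_1=u_0$ we are done. Otherwise $g(u_1)=\alpha+\eps$.

Put $L=\eps/(4\delta)$ and $h(u)=e^{-\alpha u}G(u)$. We have $g(u+t)\geq e^{-\delta t}g(u)$ for $t\geq0$. This has two consequences. First, $h'/h=g-\alpha\geq\eps/2$ on $[u_0,u_1+L]$. Second, for small $\delta$,
\[
\log\frac{G(u+2C_0)}{G(u)}\geq2C_0e^{-2C_0\delta}g(u)\geq|Z(u)|.
\]
If $L\geq2C_0$, it follows that
\[
\int_{u_0}^{u_1}e^{-\alpha u}G(u)|e^{Z(u)}|\,du\leq e^{4C_0}\int_{u_0}^{u_1}h(u+2C_0)\,du\leq\frac{2e^{4C_0}}{\eps}\,h(u_1+2C_0).
\]
The range $u\geq u_1$ contributes at least $c(L-2C_0)h(u_1+2C_0)$ to the real part. This is the larger quantity when $\delta$ is small.
\end{proof}

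The Poisson tails satisfy the hypothesis on $g$. For $j\geq1$ and $\la>0$ put
\[
g_{j,\la}(u)=\frac d{du}\log F_j(u\la)=\frac{\la P_{j-1}(u\la)}{F_j(u\la)}.
\]
This function decreases, because $F_j(z)/P_{j-1}(z)$ is a power series with nonnegative coefficients. From $F_j\geq P_j$ we get $g_{j,\la}\leq j/u$. The logarithmic derivative of $g_{j,\la}$ is $(j-1)/u-\la-g_{j,\la}$. Hence
\begin{equation}\label{slow}
0<g_{j,\la}\leq j/u,\qquad-(\la+1/u)\,g_{j,\la}\leq g_{j,\la}'\leq0.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{positive}]
For $p\leq p_0$, \eqref{S3} gives
\[
\varphi_p(x)=\rho^{j}+(1-\rho)\sum_{v<j}\rho^vS(p^{kv}x_p)=\rho^j\big(1+O_k(1-\rho)\big),\qquad j=j_p(x).
\]
So once $p_0$ is fixed we can choose $\rho$ such that
\begin{equation}\label{small}
\Big|\arg\prod_{p\leq p_0}\varphi_p(x)\Big|\leq\eps\qquad(x\in\Q).
\end{equation}
This product does not depend on $u$.

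Let $C_0=3k/\eps$, let $\delta$ be given by Lemma~\ref{rotate}, and let $\beta>0$ be small in terms of $k$ and $\eps$. We take $p_0$ large in terms of all these constants.

Suppose first that some $p>p_0$ has level $j>\beta U$. We use $F_n(z)\leq(ez/n)^n$ and \eqref{S2}. For $u\leq U$ they give
\[
|\Phi_u(x)|\leq|\varphi_p(x)|\leq\Prob(V_p\geq j/2)+p^{1-j/2}\leq(2e\la_p/\beta)^{\beta U/2}+p_0^{1-\beta U/2}\leq e^{-2U}.
\]
This proves the proposition for such $x$.

Now suppose that every $p>p_0$ has level at most $\beta U$, and let $u\geq\eps U$. Consider a prime $p>p_0$ of level $j\geq1$, and write $g_p=g_{j,\la_p}$. We have
\[
p^{-l}\,\frac{P_{j-1-l}(u\la_p)}{P_{j-1}(u\la_p)}\leq\Big(\frac{j}{u\la_pp}\Big)^l\leq(\beta/\eps^2)^l.
\]
So \eqref{local} reads
\[
\varphi_p(x)=F_j(u\la_p)(1+z_p),\qquad z_p=\frac{s_p}{\la_p}\,g_p\,(1+O(\beta)),
\]
where the last factor is real. By \eqref{S2} we have $|s_p|/\la_p\leq k/\eps$ and $|\Im s_p|/\la_p\leq1-\eps/k$. By \eqref{slow} we have $g_p\leq\beta/\eps$, so $|z_p|^2=O(\beta g_p)$. For small $\beta$ it follows that
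\[
|\log(1+z_p)|\leq C_0g_p,\qquad|\Im\log(1+z_p)|\leq g_p.
\]

Set $G(u)=\prod F_{j_p(x)}(u\la_p)$ and $Z=\sum\log(1+z_p)$, both over the primes $p>p_0$ of positive level. For large $p_0$ and $U$ we have $\la_p+1/u\leq\delta$, so Lemma~\ref{rotate} applies by \eqref{slow}. Together with \eqref{small}, it shows that the expression in the proposition is nonnegative if the integral is extended to $[\eps U,\infty)$. The extension changes it by at most $e^{-\alpha(1-\eps)U}$, since $|\Phi_u|\leq1$.
\end{proof}

\section{The size of the modulus}

\begin{lemma}\label{hecke}
The numbers $b_p$ have a limiting distribution as $p$ runs over the primes. Moreover $\sigma_k>0$ for even $k$, $\sigma_2=1/2$ and $\sigma_4=1+1/\pi$.
\end{lemma}

\begin{proof}
Fix $d\mid k$ and consider the odd primes with $\gcd(k,p-1)=d$. If $d\leq2$, then $b_p=1$ when $d=2$ and $p\equiv3\pmod4$, and $b_p=0$ otherwise. This gives $\sigma_2=1/2$. For even $k$ it also gives $b_p=1$ whenever $p\equiv-1\pmod{4k}$, so $\sigma_k$ is positive once it is known to exist.

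Let $d\geq3$. For a prime ideal $\fp\nmid d$ of $\Q(e(1/d))$ let $\chi_\fp$ be the $d$-th power residue character. For $1\leq j<d$ let $g_j(\fp)$ be the Gauss sum of $\chi_\fp^j$ divided by $-\sqrt{\mathrm N\fp}$, so that $|g_j|=1$. We use two classical theorems.
\begin{itemize}
\item If $\sum_jjn_j\equiv0\pmod d$, then $\prod_jg_j^{n_j}$ is the unitary normalization of an algebraic Hecke character (Weil \cite{We1,We2}).
\item The mean value of such a normalized character over the prime ideals, ordered by norm, is $1$ if the character is trivial and $0$ otherwise (Hecke; see \cite[Chapter XV]{La}).
\end{itemize}
Put $\psi_0=g_1^d$ and $\psi_j=g_jg_1^{-j}$. Our primes $p$ split completely. Expanding $S(a/p)$ in Gauss sums gives, for any $\fp\mid p$,
\[
b_p=\max_{\zeta^d=1}\Big|\Im\sum_{j=1}^{d-1}\zeta^jg_j\Big|=\max_{z^d=\psi_0}\Big|\Im\sum_{j=1}^{d-1}\psi_jz^j\Big|.
\]
This is a continuous function of the point $(\psi_0,\dots,\psi_{d-1})$ of a torus. By the two theorems, every monomial in the $\psi_j^{\pm1}$ has a mean value, even after multiplication by a Dirichlet character of $\mathrm N\fp$. Such characters detect the condition $\gcd(k,p-1)=d$, and prime ideals of degree greater than one have density zero. The Stone--Weierstrass theorem now gives the limiting distribution.

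Finally let $k=4$. If $p\equiv1\pmod8$, then $-1$ is a fourth power and $b_p=0$. If $p\equiv5\pmod8$, then $g_2$ is real and $g_3=-\overline{g_1}$, so
\[
b_p^2=4\max\{(\Re g_1)^2,(\Im g_1)^2\}=2+2|\Re g_1^2|.
\]
Here $g_1^2=(A+iB)/\sqrt p$ with $A^2+B^2=p$ and $A$ odd \cite[Chapter 9]{IR}. By Hecke's equidistribution theorem for Gaussian primes, $|A|/\sqrt p$ has mean $2/\pi$ in this residue class. Hence $\sigma_4=\frac12+\frac14(2+4/\pi)=1+1/\pi$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{count}]
A prime with $z_p>B\ell$ satisfies $p\leq(kU/(B\ell))^2$, and $J(z_p)\leq kUp^{-1/2}$. The second assertion therefore follows from Chebyshev's estimate.

The function $H(w)=1-w+w\log w$ decreases from $1$ to $0$ on $[0,1]$. For fixed $B$ and $0\leq j\leq z\leq B\ell$, Stirling's formula gives
\[
-\log P_j(z)=zH(j/z)+O(\log\ell).
\]
Thus $J(a\ell)=(f(a)+o(1))\ell$ uniformly for $1\leq a\leq B$, where $f(a)=aH^{-1}(1/a)$. The function $f$ is continuous and increasing, with $f(1)=0$ and $f(a)\leq a$. Only primes $p\leq(kU/\ell)^2$ have $z_p>\ell$, so the error terms contribute $o(U^2/\ell)$ to the sum.

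For fixed $a\geq1$ put $y=(U/(a\ell))^2$. Then
\[
\sum_{z_p\geq a\ell}\log p=\sum_{p\leq(b_p+t)_+^2y}\log p=(\sigma(t)+o(1))y.
\]
To see the last step, cover the range of $b_p$ by short intervals whose endpoints are not atoms of the limiting distribution, and apply Lemma~\ref{hecke} and the prime number theorem to each interval. We integrate against $df(a)$ over $[1,B]$, using dominated convergence, and obtain
\[
\sum_pJ(z_p)\log p=\Big(\sigma(t)\int_1^B\frac{df(a)}{a^2}+O_k(1/B)+o(1)\Big)\frac{U^2}{\ell}.
\]
It remains to let $B\to\infty$ and to note that
\[
\int_1^\infty\frac{df(a)}{a^2}=2\int_1^\infty H^{-1}(1/a)\frac{da}{a^2}=2\int_0^1H(w)\,dw=\frac12.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{plus}}

Fix $\eps=1/(20k)$, so that $\alpha>1$. Let $\delta$ be given by Lemma~\ref{rotate} with $C_0=1$, and put $u_0=2/\delta$. In this section $\la_p=4kp^{-1/2}$, and $p_0\geq k$ is so large that $\la_p\leq\min(\delta/2,1/10)$ for $p>p_0$. For $p\leq p_0$ choose $V_p$ as before, so that \eqref{small} holds. For $p>p_0$ and $u\geq u_0$ take $V_p$ geometric, with
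\[
\Prob(V_p\geq j)=\rho_p^j,\qquad\rho_p=1-e^{-u\la_p}=F_1(u\la_p).
\]
Since $p\rho_p\geq2$, formula \eqref{local} gives $\varphi_p(x)=\rho_p^{j_p(x)}(1+z_p)$, where
\[
|z_p|\leq2|s_p|\frac{1-\rho_p}{\rho_p}\leq\frac12g_{1,\la_p}(u)\leq\frac12.
\]
By \eqref{slow}, Lemma~\ref{rotate} applies to $G=\prod_{p>p_0}\rho_p^{j_p(x)}$. Therefore
\[
\Psi(x):=\int_{u_0}^\infty\alpha e^{-\alpha(u-u_0)}\prod_p\varphi_p(x)\,du
\quad\text{satisfies}\quad\Re(e^{i\theta}\Psi(x))\geq0\quad(|\theta|\leq\eps).
\]

We now truncate without introducing signs. Let $y$ be large. Put $V_p=0$ for $p>y$. For $p_0<p\leq y$ replace $u$ in the definition of $\rho_p$ by $\min(u,u_p)$, where $u_p=u_0+\log(y/p)$. Choose $u\geq u_0$ with density $\alpha e^{-\alpha(u-u_0)}$, then choose the modified $V_p$ independently, and let $\mathbf m=\prod_pp^{V_p}$. We claim that
\begin{equation}\label{cap}
\E\,S(\mathbf m^kx)=\Psi(x)+O(y^{-1/2}).
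\end{equation}
Nothing has changed unless the denominator of $x$ has a prime factor exceeding $p_0$. Let $p$ be the largest one. Both before and after the modification,
\[
|\varphi_p(x)|\leq\Prob(V_p\geq1)+|S(x_p)|\lesssim up^{-1/2}.
\]
This gives \eqref{cap} if $p>y$. If $p\leq y$, the two integrands agree for $u\leq u_p$, and the remaining range contributes $O(u_p(p/y)^\alpha p^{-1/2})=O(y^{-1/2})$.

Next we bound $\mathbf m$. Given $u$, let $n_p$ be the mean of $V_p$. Then $n_p\lesssim1$ for $p\leq p_0$, and $n_p\leq e^{u_p\la_p}-1\lesssim y^{1/10}$ for $p_0<p\leq y$. For $p\geq(\log y)^2$ the latter bound gives $n_p\lesssim u_p\la_p$. It follows that $\sum_pn_p\log p\lesssim\sqrt y$. With $\tau=y^{-1/4}$ we obtain, uniformly in $u$,
\[
\E(\mathbf m^\tau\mid u)=\prod_{p\leq y}\big(1-n_p(p^\tau-1)\big)^{-1}\leq\exp(C_1\tau\sqrt y)
\]
for a constant $C_1\geq1$. Hence $\Prob(\log\mathbf m>2C_1\sqrt y)\leq\exp(-y^{1/4})$.

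Choose $y$ by $2C_1\sqrt y=\kappa\log M$. Put $C(m)=\Prob(\mathbf m=m)$ for $m\leq M^\kappa$ and $C(m)=0$ otherwise. By \eqref{cap}, Lemma~\ref{transfer} applies with $D=1$ and $\eta\lesssim y^{-1/2}$. This gives $\gamma_k^+(N)\lesssim1/\log N$.

The reverse inequality is Ruzsa's when $k=2$; compare also \cite{NS}. We include a proof for all $k$. Let $p\equiv1\pmod{2k}$. As $a$ runs over the nonzero residues, the numbers $\sqrt p\,S(a/p)$ are real and bounded by $k-1$, with mean $0$ and mean square $k-1$. Their absolute values thus have mean at least $1$, so one of them is at most $-1/2$. For this $a$, the average $w$ of $e(am^k/p)$ over the units $m$ satisfies $w\leq-1/(2\sqrt p)$.

Let $T$ be as in \eqref{T} with nonnegative coefficients, and put $B_p=a_0+\sum_{p\mid n}a_n$. Averaging $T(am^k/p)$ over the units gives $B_p+w(1-B_p)\geq0$, so $B_p\geq1/(4\sqrt p)$. Multiply by $\log p$ and sum over such $p\leq y$. The result is $\sqrt y\lesssim a_0y+\log M$. Taking $\sqrt y$ to be a large multiple of $\log M$ gives $a_0\gtrsim1/\log N$. \qed

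\section{The lower bound for even powers}

We test $T$ against probability measures whose Fourier coefficients at $k$-th powers depend holomorphically on a parameter. Let $k$ be even and let $\eps$ be small. In this section we set
\[
\la_p=(b_p-\eps)_+p^{-1/2},\qquad\ell=\log U,\qquad\mathcal P=\{p:\ell<U\la_p\leq\ell/\eps\}.
\]
Put $J_p=J(U\la_p)$ and $D=\prod_{p\in\mathcal P}p^{J_p}$. Lemma~\ref{count} gives $\log D=(\sigma_k+O_k(\eps))U^2/(2\ell)$. We can therefore choose
\begin{equation}\label{U}
U=(1+O_k(\eps))\big(\sigma_k^{-1}\log M\log\log M\big)^{1/2}\qquad\text{with}\qquad D>M.
\end{equation}

Every $p\in\mathcal P$ has $b_p>\eps$, $p\leq(kU)^2$, $1\leq J_p\leq\ell/\eps$ and $0<\la_p\leq\ell/(\eps U)$. In particular $p\nmid k$ for large $U$. Let $r_0=\min_{p\in\mathcal P}p^{-kJ_p}$, so that $\log(1/r_0)\lesssim\ell^2$. Define
\[
\mathcal D=\{t:|t|\leq r_0\}\cup\{t_1+it_2:t_1>0,\ |t_2|\leq\min(1,t_1/\ell^2)\}.
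\]

\begin{prop}\label{measure}
Let $U$ be large, $p\in\mathcal P$ and $t\in\mathcal D$. There is a probability measure $\nu_{p,t}$ on $\R/\Z$ such that
\[
\int e(n^k\xi)\,d\nu_{p,t}(\xi)=F_{J_p-v_p(n)}(t\la_p)\qquad(n\geq1).
\]
Moreover $\nu_{p,U}(\{0\})\geq F_{J_p}(U\la_p)$.
\end{prop}

\begin{proof}
Write $J=J_p$, $\la=\la_p$ and $y_v=F_{J-v}(t\la)$ for $0\leq v\leq J$. Thus $y_J=1$.

Suppose first that $|t|\leq r_0$. Then $|y_v|\leq r_0$ for $v<J$. Define $f$ on $\Z/p^{kJ}\Z$ by $f(0)=1$, by
\[
f(n^k)=y_{v_p(n)},\qquad f(-n^k)=\overline{y_{v_p(n)}}\qquad(p^J\nmid n),
\]
and by $f=0$ elsewhere. This is consistent, because $b_p>0$ implies that $-1$ is not a $k$-th power modulo $p$. The Fourier transform of $f$ is real. It is nonnegative since $\sum_{m\neq0}|f(m)|\leq1$. So $f$ is the sequence of Fourier coefficients of a probability measure, as required.

Now let $t=t_1+it_2$ lie in the second part of $\mathcal D$. Let $m$ be a uniformly random unit modulo $p^{kJ}$. Choose $a$ so that $w=\E\,e(am^k/p)$ has $\Im w=b_p\sqrt p/(p-1)$. Since $|w|\leq k\sqrt p/(p-1)$, we have
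\begin{equation}\label{w}
\la\leq(1-\eps/k)\Im w,\qquad|\Re w|\leq(k/\eps)\Im w.
\end{equation}

For $0\leq v<J$ let $\nu_v^\pm$ be the law of $\pm am^k/p^{kv+1}$, and let $\nu_v^0$ be the law of $m^k/p^{kv+2}$. Because $p\nmid k$, we have $\E\,e(cm^k/p^l)=0$ whenever $p\nmid c$ and $l\geq2$. The integrals of $e(n^k\xi)$ against $\nu_v^+,\nu_v^-,\nu_v^0$ are therefore
\[
1,1,1\ \text{ if }v_p(n)>v;\qquad w,\overline w,0\ \text{ if }v_p(n)=v;\qquad0,0,0\ \text{ if }v_p(n)<v.
\]
Put $q_v=|\Im y_v|/\Im w$ and $c_v=\Re y_v-q_v\Re w$, so that $q_J=0$ and $c_J=1$. Define
\[
\nu_{p,t}=c_0\delta_0+\sum_{v<J}\big(q_v\nu_v^\pm+(c_{v+1}-c_v-q_v)\nu_v^0\big),
\]
where $\delta_0$ is the unit mass at $0$ and the sign is that of $\Im y_v$. The total mass is $1$. The integral of $e(n^k\xi)$ is $1$ if $v_p(n)\geq J$. If $v_p(n)=v<J$, it is $c_v+q_v(\Re w\pm i\Im w)=y_v$. For $t=U$ we have $c_0=F_J(U\la)$. It remains to check that the coefficients are nonnegative.

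Write $\Pi_l=P_l(t_1\la)$. We have $\la|t_2|=o(1)$ and $J|t_2|/t_1=o(1)$ as $U\to\infty$, uniformly in $p$ and $t$. Hence $P_l(z)=(1+o(1))\Pi_l$ for $l\leq J$ and $z$ on the segment from $t_1\la$ to $t\la$. Let $v<J$ and $l=J-v-1$. Integrating $F_{l+1}'=P_l$ along this segment gives
\begin{equation}\label{segment}
|y_v-F_{l+1}(t_1\la)|\leq(1+o(1))|t_2|\la\Pi_l.
\end{equation}
The right side is $o(\Pi_l)$. It is also $o(\Pi_{l+1})$, because $\la\Pi_l=(l+1)\Pi_{l+1}/t_1$. From \eqref{w}, \eqref{segment} and $|t_2|\leq1$ we obtain
\[
q_v\leq(1-\eps/k+o(1))\Pi_l,\qquad c_v=F_{l+1}(t_1\la)+o(\min(\Pi_l,\Pi_{l+1})).
\]
Using the second relation for both $v$ and $v+1$ (or $c_J=1$), we find that $c_{v+1}-c_v=(1+o(1))\Pi_l\geq q_v$. Finally $c_0=F_J(t_1\la)+o(\Pi_J)\geq0$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{main}]
Let $T$ be as in \eqref{T}. The function
\[
h(t)=a_0+\Re\sum_{1\leq n\leq M}a_n\prod_{p\in\mathcal P}F_{J_p-v_p(n)}(t\la_p)
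\]
is harmonic in the plane. No $n\leq M$ is divisible by $D$, and $F_j(0)=0$ for $j\geq1$. So $h(0)=a_0$.

For $t\in\mathcal D$ let $\nu_t$ be the convolution of the measures $\nu_{p,t}$, $p\in\mathcal P$. Then $h(t)=\int T\,d\nu_t\geq\nu_t(\{0\})$. In particular $h\geq0$ on $\mathcal D$. By the definition of $J_p$ we have $F_{J_p}(U\la_p)\geq1-J_p/U$. Since $\sum_pJ_p\lesssim\log D\lesssim U^2/\ell$, it follows that
\begin{equation}\label{top}
h(U)\geq\prod_{p\in\mathcal P}(1-J_p/U)\geq e^{-O(U/\ell)}.
\end{equation}

We now bound the growth of $h$ along the real axis. Harnack's inequality gives $h(r_0/2)\leq3a_0$. It also shows that, at the center of a disc of radius $r$, the gradient of a nonnegative harmonic function is at most $2/r$ times its value. For $0<t\leq2\ell^2$ the disc of radius $t/(4\ell^2)$ about $t$ lies in $\mathcal D$. Thus $|h'(t)|\leq8\ell^2h(t)/t$, and so
\[
h(2\ell^2)\leq a_0e^{O(\ell^4)}.
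\]
For $t\geq2\ell^2$ the map
\[
z\mapsto t+\frac2\pi\log\frac{1+z}{1-z}
\]
sends the disc $|z|<1-\eps$ into $\mathcal D$, and its derivative at $0$ is $4/\pi$. The gradient bound for the composition with $h$ gives $|h'(t)|\leq\frac{\pi}{2(1-\eps)}h(t)$. Therefore
\[
h(U)\leq a_0\exp\Big(\frac{\pi U}{2(1-\eps)}+O(\ell^4)\Big).
\]
Comparing with \eqref{top}, we get $a_0\geq\exp(-(\pi/2+O_k(\eps))U)$ for large $N$. By \eqref{U}, and since $\eps$ is arbitrary, this completes the proof of Theorem~\ref{main}.
\end{proof}

\begin{thebibliography}{FLMMR}

\bibitem[Bo]{Bo} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--41.

\bibitem[CH]{CH} B. Cook and K. Hughes, \emph{Bounds for lacunary maximal functions given by Birch--Magyar averages}, Trans. Amer. Math. Soc. \textbf{374} (2021).

\bibitem[FL]{FL} S. Fan and A. Lott, preprint on the van der Corput property for squares; reference [4] of \cite{FLMMR}.

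\bibitem[FLMMR]{FLMMR} S. Fan, A. Lott, \'A. Magyar, M. Matolcsi and I. Z. Ruzsa, \emph{On the van der Corput property for cubes}, arXiv:2611.05267.

\bibitem[Gr]{Gr} B. Green, \emph{On S\'ark\"ozy's theorem for shifted primes}, arXiv:2206.08001.

\bibitem[GS]{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.

\bibitem[IR]{IR} K. Ireland and M. Rosen, \emph{A classical introduction to modern number theory}, 2nd ed., Springer, 1990.

\bibitem[KM]{KM} T. Kamae and M. Mend\`es France, \emph{Van der Corput's difference theorem}, Israel J. Math. \textbf{31} (1978), 335--342.

\bibitem[La]{La} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.

\bibitem[MR]{MR} M. Matolcsi and I. Z. Ruzsa, \emph{Difference sets and positive exponential sums II: cubic residues in cyclic groups}, arXiv:2406.00406.

\bibitem[Mo]{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS \textbf{84}, Amer. Math. Soc., 1994.

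\bibitem[NS]{NS} M. Nin\v{c}evi\'c and S. Slijep\v{c}evi\'c, \emph{Positive exponential sums and odd polynomials}, arXiv:1301.3655.

\bibitem[OA]{OA} OpenAI, \emph{A power saving for square-difference-free sets}, preprint, 2026, github.com/openai/math.

\bibitem[Ru]{Ru} I. Z. Ruzsa, \emph{Connections between the uniform distribution of a sequence and its differences}, Topics in classical number theory (Budapest, 1981), North-Holland, 1984, 1419--1443.

\bibitem[Sl]{Sl} S. Slijep\v{c}evi\'c, \emph{On van der Corput property of squares}, arXiv:1003.3780.

\bibitem[Va]{Va} R. C. Vaughan, \emph{The Hardy--Littlewood method}, 2nd ed., Cambridge University Press, 1997.

\bibitem[We1]{We1} A. Weil, \emph{Jacobi sums as ``Gr\"ossencharaktere''}, Trans. Amer. Math. Soc. \textbf{73} (1952), 487--495.

\bibitem[We2]{We2} A. Weil, \emph{Sommes de Jacobi et caract\`eres de Hecke}, Nachr. Akad. Wiss. G\"ottingen Math.-Phys. Kl. II (1974), 1--14.

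\end{thebibliography}

\end{document}
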